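\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newcommand{\dd}{{\rm d}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\numberwithin{equation}{section}

\begin{document}

\title{A short proof of the density theorem for ${\rm GL}(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{exceptional eigenvalues, density hypothesis, theta series, Bessel's inequality}
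\subjclass[2020]{Primary 11F72, 11F30}

\begin{abstract}
Blomer's density theorem for non-tempered Maa{\ss} cusp forms on $\Gamma_0(q) \subseteq \SL_n(\ZZ)$, $n \geq 3$, is proved without a trace formula and without Kloosterman sums. They are replaced by Bessel's inequality and a count of lattice points in the plane. The argument gives the same exponent for all levels $q$, prime or not.
\end{abstract}

\maketitle

\section{Introduction}

According to the Ramanujan conjecture, every local component of a unitary cuspidal automorphic representation of $\GL(n)$ is tempered. For many purposes it is enough to know that exceptions are rare within a family, and that they become rarer the further they are from being tempered. Statements of this kind are called density theorems.

Let $\Gamma_0(q)$ be the group of all $\gamma \in \SL_n(\ZZ)$ such that $q$ divides the first $n-1$ entries of the last row. Given a bounded interval $I \subseteq [0,\infty)$, let $\cF_I(q)$ be the set of cuspidal automorphic representations generated by Hecke--Maa{\ss} forms on $\Gamma_0(q)$ whose Laplace eigenvalue lies in $I$. At a place $v \nmid q$ of $\QQ$ (this includes $v = \infty$), such a representation $\pi$ has Langlands parameters $\mu_\pi(v,1), \ldots, \mu_\pi(v,n)$, and we put
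$$\sigma_\pi(v) = \max_j |\Re \mu_\pi(v,j)|, \qquad N_v(\sigma, \cF_I(q)) = |\{\pi \in \cF_I(q) \mid \sigma_\pi(v) \geq \sigma\}|.$$
In this setting Sarnak's density hypothesis \cite{Sa} is the bound $N_v(\sigma, \cF_I(q)) \ll q^{n-1-2\sigma+\varepsilon}$. For prime $q$, Blomer \cite[Theorem 1]{Bl} obtained twice this saving. The purpose of this note is to give a short proof of his theorem, in which the primality of $q$ plays no role.

\begin{theorem}\label{thm1}
Let $n \geq 3$ and $q \in \NN$, let $v \nmid q$ be a place of $\QQ$, and let $I \subseteq [0,\infty)$ be a bounded interval. For all $\sigma \geq 0$ and $\varepsilon > 0$ we have
$$N_v(\sigma, \cF_I(q)) \ll_{I,v,n,\varepsilon} q^{n-1-4\sigma+\varepsilon}.$$
\end{theorem}

The corresponding bound for $n = 2$, which is not covered here, goes back to Iwaniec \cite{Iw1}, see also \cite{Hu}. The case $n=3$, $v = \infty$, $q$ prime is due to Blomer, Buttcane and Maga \cite{BBM}. These papers rest on the Kuznetsov formula, as do \cite{Bl} and the later work on principal congruence subgroups \cite{AB, ABN}. Lichtman and Pascadi \cite{LP} found a different approach through Rankin--Selberg $L$-functions. Their bound for $\cF_I(q)$ is stronger than Theorem \ref{thm1} for large $\sigma$, but it gives no saving for $\sigma \leq 1/4$.

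As in \cite{Bl}, the theorem is a consequence of a mean value estimate. Let $\lambda_\pi(m)$ be the $m$-th Dirichlet coefficient of $L(s,\pi)$. The following result contains \cite[Theorem 2]{Bl}.

\begin{theorem}\label{thm2}
Let $n$, $q$, $I$ and $\varepsilon$ be as in Theorem \ref{thm1}. For all $m \in \NN$ and $Z \geq 1$ we have
$$\sum_{\pi \in \cF_I(q)} |\lambda_\pi(m)|^2 Z^{2\sigma_\pi(\infty)} \ll_{I,n,\varepsilon} q^{n-1+\varepsilon}\Big(1 + \frac{mZ}{q^2}\Big).$$
\end{theorem}

We explain informally where the threshold $q^2$ comes from. Put $Y = mZ$. The quantity $|\lambda_\pi(m)| Z^{\sigma_\pi(\infty)}$ is detected by a Fourier coefficient along the matrices $g = u\,\diag(1/Y,1,\ldots,1)$, where $u = (u_{ij})$ is unipotent and upper triangular. If we bound such a coefficient by the $L^2$-norm, we lose the multiplicity with which a neighbourhood of these matrices covers the quotient by $\Gamma_0(q)$. Modulo the mirabolic subgroup, this multiplicity is at most the number of integral row vectors $\xi \equiv (0,\ldots,0,\ast) \pmod q$ with $\|\xi g\| \ll 1$. The first two entries of $\xi$ leave $O(1)$ choices for the others. Since $n \geq 3$, both are divisible by $q$, say $(\xi_1,\xi_2) = q(c,d)$, and we have to count the solutions of
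$$|c| \ll Y/q, \qquad |cu_{12} + d| \ll 1/q.$$
There can be as many as $Y/q$ of them, but on average over $u_{12}$ there are only $O(1 + Y/q^2)$. This count involves no entry of $u$ other than $u_{12}$, so it does not interfere with Bessel's inequality in the columns $n, n-1, \ldots, 3$ of $u$. In the remaining variable $u_{12}$ we want just one Fourier coefficient, and then the Cauchy--Schwarz inequality allows us to replace the count by its average.

The rigorous version of this sketch is the following inequality. The normalized Fourier coefficient $\cW_m$ and the measures are defined in Section \ref{sec2}.

\begin{theorem}\label{thm3}
Let $n \geq 3$, $q, m \in \NN$ and $D > 0$. Every bounded continuous function $\varphi$ on $\Gamma_0(q)\backslash \SL_n(\RR)/{\rm SO}_n(\RR)$ satisfies
$$\int_{a_1\cdots a_n = D} |\cW_m\varphi(a)|^2 \frac{e^{-\pi a_n^2}}{M_n(a)}\, \dd^\times a \leq \|\varphi\|^2,$$
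where for $k \geq 2$ and $a = \diag(a_1,\ldots,a_k)$ we write
\begin{equation}\label{defM}
M_k(a) = \Big(1 + \frac{1}{a_2} + \frac{1}{q^2a_1a_2}\Big)\prod_{j=3}^k \Big(1 + \frac{1}{a_j}\Big).
\end{equation}
\end{theorem}

Theorem \ref{thm3} is proved from scratch in Section \ref{sec3}. It takes the place of the Kuznetsov formula in \cite{Bl} and of the whole analysis of its arithmetic side: the Bruhat decomposition, the evaluation of Kloosterman sums of modulus $(q,\ldots,q)$, the count of Kloosterman sets from \cite{DR}, the estimation of orbital integrals and, for $n=3$, a Weil-type bound. A second simplification concerns the infinite place. Instead of studying Whittaker functions near the origin as in \cite[Lemmas 5 and 6]{Bl}, we apply an archimedean Hecke operator whose eigenvalue is the inverse Mellin transform of $n$ gamma factors. The only results that we quote are standard facts about a single newform, chiefly the Rankin--Selberg formula for its norm and Li's bound for the residue in that formula. Both are also used in \cite{Bl}.

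The ingredients have the following origins. Bounding Fourier coefficients by Parseval's identity and a covering multiplicity is classical for $\GL(2)$, see \cite[Chapter 3]{Iw2}. The closest precursor for $\GL(n)$ is Venkatesh's large sieve inequality \cite{Ve}, which comes from the geometry of fundamental domains and covers the range $m \leq q^{1/(2n-2)}$. Proceeding one column at a time is the familiar unfolding of Piatetski-Shapiro and Shalika, as in \cite{JS}. The archimedean operator is the Gaussian of Godement and Jacquet \cite{GJ}, restricted to matrices of fixed determinant, and its action on Whittaker functions is the Baxter operator of Gerasimov, Lebedev and Oblezin \cite{GLO}. The passage from Theorem \ref{thm2} to Theorem \ref{thm1} is the one in \cite{Bl}. The new step is to carry the reciprocal of a theta series through the unfolding and to average it only at the very end.

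\section{Basic notation}\label{sec2}

We fix $n \geq 3$ and write $e(x) = e^{2\pi i x}$ and $\Gamma_\RR(s) = \pi^{-s/2}\Gamma(s/2)$. For a vector or a matrix, $\|\cdot\|^2$ is the sum of the squares of the entries. Implied constants may depend on $n$, $I$ and $\varepsilon$.

For $k \geq 2$ let $U_k \subseteq \GL_k$ be the group of upper triangular unipotent matrices, and let $K_k = {\rm SO}_k(\RR)$. Put $e_k = (0,\ldots,0,1) \in \ZZ^k$, and let $P_k \subseteq \SL_k(\ZZ)$ consist of the matrices with last row $e_k$. Thus a coset $P_k\gamma \subseteq \SL_k(\ZZ)$ is determined by the row $e_k\gamma$.

For $D > 0$ let $X_k(D)$ be the set of real $k$-by-$k$ matrices of determinant $D$, and let $A_k(D)$ be the subset of diagonal matrices $a = \diag(a_1,\ldots,a_k)$ with positive entries. In the Iwasawa coordinates $g = ua\kappa$ with $u \in U_k(\RR)$, $a \in A_k(D)$, $\kappa \in K_k$, we equip $X_k(D)$ with the measure
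$$\dd g = \frac{\dd u\, \dd^\times a\, \dd\kappa}{\delta(a)}, \qquad \delta(a) = \prod_{i<j}\frac{a_i}{a_j}, \qquad \dd u = \prod_{i<j}\dd u_{ij}, \qquad \dd^\times a = \prod_{j=2}^k \frac{\dd a_j}{a_j},$$
where $K_k$ has volume $1$. Under scaling by $D^{-1/k}$ this becomes a Haar measure on $\SL_k(\RR)$ that is independent of $D$. Functions on $\cH = \SL_n(\RR)/K_n$ are regarded as functions on all matrices of positive determinant, invariant under positive scalars. For a function $\varphi$ on $\Gamma_0(q)\backslash\cH$ the quantity
$$\|\varphi\|^2 = \int_{\Gamma_0(q)\backslash X_n(D)} |\varphi(g)|^2\, \dd g$$
is then independent of $D$.

For $k \geq 3$, $y > 0$, $h \in X_{k-1}(D/y)$ and a column vector $x \in \RR^{k-1}$ put
$$[h,x,y] = \begin{pmatrix} h & yx \\ 0 & y\end{pmatrix} \in X_k(D).$$
The group $P_k$ acts on these matrices by $[h,x,y] \mapsto [\gamma h, \gamma x + l, y]$ with $\gamma \in \SL_{k-1}(\ZZ)$ and $l \in \ZZ^{k-1}$, and
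\begin{equation}\label{delta}
\delta(\diag(a,y)) = Dy^{-k}\delta(a), \qquad a \in A_{k-1}(D/y).
\end{equation}
Hence every measurable function $F \geq 0$ on $P_k\backslash X_k(D)/K_k$ satisfies
\begin{equation}\label{fubini}
\int_{P_k\backslash X_k(D)} F(g)\, \dd g = \int_0^\infty \int_{\SL_{k-1}(\ZZ)\backslash X_{k-1}(D/y)} \int_{(\RR/\ZZ)^{k-1}} F([h,x,y])\, \dd x\, \dd h\, \frac{y^k}{D}\frac{\dd y}{y}.
\end{equation}

Finally, for $m \in \NN$ and $u \in U_k(\RR)$ let $\psi_m(u) = e(mu_{12} + u_{23} + \ldots + u_{k-1,k})$. If $f$ is continuous and left $U_k(\ZZ)$-invariant, we put
\begin{equation}\label{defW}
\cW_m f(a) = \delta(a)^{-1/2}\int_{U_k(\ZZ)\backslash U_k(\RR)} f(ua)\overline{\psi_m(u)}\, \dd u.
\end{equation}

\section{Theta series}\label{sec3}

Consider the lattices of row vectors
$$\cL_n = (q\ZZ)^{n-1}\times\ZZ, \qquad \cL_k = (q\ZZ)^k \quad (2 \leq k \leq n-1),$$
and for $g \in X_k(D)$ let
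$$\Theta_k(g) = \sum_{\xi\in\cL_k} e^{-\pi\|\xi g\|^2}.$$
This function is right $K_k$-invariant. On the left it is invariant under $\Gamma_0(q)$ if $k = n$, and under $\SL_k(\ZZ)$ if $k < n$. In particular, it is always left $P_k$-invariant.

\begin{lemma}\label{theta}
{\rm (a)} For $3 \leq k \leq n$ we have $\Theta_k([h,x,y]) \leq (1 + 1/y)\,\Theta_{k-1}(h)$.

{\rm (b)} For $a \in A_2(D)$ we have $\int_0^1 \Theta_2\big(\left(\begin{smallmatrix} 1 & x\\ & 1\end{smallmatrix}\right)a\big)\, \dd x \leq M_2(a)$.
\end{lemma}

\textbf{Proof.} Comparison with an integral gives
\begin{equation}\label{gauss}
\sum_{d \in \ZZ\setminus\{0\}} e^{-\pi y^2d^2} \leq \frac{1}{y}, \qquad y > 0.
\end{equation}
The periodic function $z \mapsto \sum_{d\in\ZZ} e^{-\pi y^2(z+d)^2}$ has positive Fourier coefficients. It is therefore largest at $z=0$, and so it is at most $1 + 1/y$. Part (a) follows, since $\cL_k \subseteq \cL_{k-1}\times\ZZ$ and $(\xi,d)[h,x,y] = (\xi h, y(\xi x + d))$.

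The integral in (b) is
$$\sum_{c\in\ZZ} e^{-\pi q^2a_1^2c^2}\int_0^1\sum_{d\in\ZZ} e^{-\pi q^2a_2^2(cx+d)^2}\, \dd x.$$
By \eqref{gauss}, the term $c = 0$ is at most $1 + 1/(qa_2)$. For $c \neq 0$ the $x$-integral equals $1/(qa_2)$, so by \eqref{gauss} these terms contribute at most $1/(q^2a_1a_2)$. \hfill $\square$\\

The next lemma is the heart of the argument. All integrands in its statement are non-negative, so no question of convergence arises.

\begin{lemma}\label{induction}
Let $2 \leq k \leq n$, $m \in \NN$ and $D > 0$, and let $f$ be a bounded continuous function on $P_k\backslash X_k(D)/K_k$. Then
\begin{equation}\label{claim}
\int_{A_k(D)} \frac{|\cW_mf(a)|^2}{M_k(a)}\, \dd^\times a \leq \int_{P_k\backslash X_k(D)} \frac{|f(g)|^2}{\Theta_k(g)}\, \dd g.
\end{equation}
\end{lemma}

\textbf{Proof.} We argue by induction on $k$. For $k = 2$ we have $P_2 = U_2(\ZZ)$. The Cauchy--Schwarz inequality and Lemma \ref{theta}(b) give
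$$|\cW_mf(a)|^2 \leq \frac{M_2(a)}{\delta(a)}\int_{U_2(\ZZ)\backslash U_2(\RR)} \frac{|f(ua)|^2}{\Theta_2(ua)}\, \dd u,$$
and it remains to divide by $M_2(a)$ and to integrate over $a$.

Now let $k \geq 3$. For $y > 0$ and $h \in X_{k-1}(D/y)$ put
$$f_y(h) = \int_{(\RR/\ZZ)^{k-1}} f([h,x,y])\, e(-x_{k-1})\, \dd x.$$
If $\gamma \in \SL_{k-1}(\ZZ)$, then the substitution $x \mapsto \gamma x$ and the $P_k$-invariance of $f$ show that
$$f_y(\gamma h) = \int_{(\RR/\ZZ)^{k-1}} f([h,x,y])\, e(-(e_{k-1}\gamma) x)\, \dd x.$$
This is the Fourier coefficient of $x \mapsto f([h,x,y])$ at the last row of $\gamma$. Thus $f_y$ is a bounded continuous function on $P_{k-1}\backslash X_{k-1}(D/y)/K_{k-1}$, and Bessel's inequality yields
$$\int_{(\RR/\ZZ)^{k-1}} |f([h,x,y])|^2\, \dd x \geq \sum_{\gamma\in P_{k-1}\backslash \SL_{k-1}(\ZZ)} |f_y(\gamma h)|^2.$$
To the right hand side of \eqref{claim} we apply \eqref{fubini}, then Lemma \ref{theta}(a), and then the last inequality. Since $\Theta_{k-1}$ is $\SL_{k-1}(\ZZ)$-invariant, the sum over $\gamma$ can be unfolded. Using the induction hypothesis in the second step, we obtain
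\begin{align*}
\int_{P_k\backslash X_k(D)} \frac{|f(g)|^2}{\Theta_k(g)}\, \dd g
&\geq \int_0^\infty \frac{1}{1+1/y}\int_{P_{k-1}\backslash X_{k-1}(D/y)} \frac{|f_y(h)|^2}{\Theta_{k-1}(h)}\, \dd h\, \frac{y^k}{D}\frac{\dd y}{y}\\
&\geq \int_0^\infty\int_{A_{k-1}(D/y)} \frac{|\cW_mf_y(a)|^2}{(1+1/y)M_{k-1}(a)}\, \dd^\times a\, \frac{y^k}{D}\frac{\dd y}{y}.
\end{align*}
By \eqref{defM} we have $(1+1/y)M_{k-1}(a) = M_k(\diag(a,y))$, and by \eqref{delta} and \eqref{defW} we have
$$(y^k/D)^{1/2}\,\cW_mf_y(a) = \cW_mf(\diag(a,y)).$$
Hence the last double integral is the left hand side of \eqref{claim}. \hfill $\square$\\

For the \textbf{proof of Theorem \ref{thm3}} we take $k = n$ and $f(g) = \varphi(g)e^{-\pi\|e_ng\|^2/2}$ in Lemma \ref{induction}. Since $\|e_nua\| = a_n$, the left hand side of \eqref{claim} is the integral to be estimated. The right hand side equals
$$\int_{\Gamma_0(q)\backslash X_n(D)} \frac{|\varphi(g)|^2}{\Theta_n(g)}\sum_{\gamma\in P_n\backslash\Gamma_0(q)} e^{-\pi\|e_n\gamma g\|^2}\, \dd g.$$
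The rows $e_n\gamma$ are distinct elements of $\cL_n$, so the sum is at most $\Theta_n(g)$. \hfill $\square$

\section{Automorphic forms and Whittaker functions}\label{sec4}

We first collect the standard facts that we need. Each $\pi \in \cF_I(q)$ has trivial central character and conductor dividing $q$. Let $\varphi_\pi$ be its newform \cite{JPSS}, fixed by $K_n$, viewed as a function on $\Gamma_0(q)\backslash\cH$ and scaled so that $\|\varphi_\pi\| = 1$. The functions $\varphi_\pi$ are bounded, smooth and orthonormal.

Write $L(s,\pi) = \prod_p\prod_{j=1}^n(1 - \alpha_j(p)p^{-s})^{-1}$, and let $\mu = (\mu_1,\ldots,\mu_n)$ be the archimedean parameter of $\pi$. Thus the invariant differential operators have the same eigenvalues on $\varphi_\pi$ as on the function
$$\chi_\mu(ua\kappa) = \delta(a)^{1/2}a^\mu, \qquad a^\mu = a_1^{\mu_1}\cdots a_n^{\mu_n}.$$
Since $\pi$ is unitary, we have $\max_j|\alpha_j(p)| = p^{\sigma_\pi(p)}$ for $p \nmid q$ and $\min_j\Re\mu_j = -\sigma_\pi(\infty)$. By \cite{LRS, MS} we have, for all $j$ and all primes $p$,
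\begin{equation}\label{lrs}
|\Re\mu_j| \leq \vartheta, \qquad |\alpha_j(p)| \leq p^{\vartheta}, \qquad \vartheta = \frac12 - \frac{1}{n^2+1}.
\end{equation}
As the Laplace eigenvalue $(n^3-n)/24 - \frac12\sum_j\mu_j^2$ lies in $I$, there is $T = T(I,n) \geq 1$ such that $\mu$ belongs to the compact set
$$\Omega = \{\mu\in\CC^n \mid \mu_1 + \ldots + \mu_n = 0,\ |\Re\mu_j| \leq \vartheta,\ |\Im\mu_j| \leq T\}.$$

The adelic Whittaker function of $\varphi_\pi$ factors as $\rho_\pi W_\mu\prod_pW_p$ with $\rho_\pi \in \CC$ and $W_p(1) = 1$. Here $W_\mu$ is the completed spherical Whittaker function, which is entire in $\mu$ and does not vanish identically for any $\mu$, see \cite{Ja, St}. By \cite{Sh} and \cite[Theorem 4.1]{Mi}, for every prime $p$ and every partition $\nu = (\nu_1 \geq \ldots \geq \nu_{n-1} \geq \nu_n = 0)$ we have
$$W_p(\diag(p^{\nu_1},\ldots,p^{\nu_n})) = p^{-\sum_j(\frac{n+1}{2}-j)\nu_j}\, s_\nu(\alpha(p)),$$
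where $s_\nu$ is the Schur polynomial. In particular, $\prod_pW_p({\bf m}) = \delta({\bf m})^{-1/2}\lambda_\pi(m)$ for ${\bf m} = \diag(m,1,\ldots,1)$. Since $\psi_m(u) = \psi_1({\bf m}u{\bf m}^{-1})$, this gives the usual relation between Fourier coefficients and Hecke eigenvalues:
\begin{equation}\label{hecke}
\cW_m\varphi_\pi(a) = \lambda_\pi(m)\,w_\pi({\bf m}a), \qquad\text{where}\quad w_\pi = \cW_1\varphi_\pi = \rho_\pi\,\delta^{-1/2}W_\mu.
\end{equation}

The Rankin--Selberg method \cite[Section 4]{JS}, with Stade's evaluation \cite[Theorem 1.1]{St} of the archimedean integral, gives
\begin{equation}\label{rs}
\frac{1}{[\SL_n(\ZZ):\Gamma_0(q)]} = C_n|\rho_\pi|^2\prod_{i,j}\Gamma_\RR(1+\mu_i+\bar\mu_j)\; \underset{s=1}{\rm res}\prod_pR_p(s).
\end{equation}
Here $C_n > 0$ depends only on $n$, and $R_p(s) = \sum_\nu|s_\nu(\alpha(p))|^2p^{-(\nu_1+\ldots+\nu_n)s}$, summed over the partitions with $\nu_n = 0$. Finally, Li's bound \cite[Theorem 2]{Li} gives
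\begin{equation}\label{li}
\underset{s=1}{\rm res}\, L(s,\pi\times\tilde\pi) \ll q^\varepsilon.
\end{equation}
We use \eqref{rs} and \eqref{li} only through the following well-known consequence, cf.\ \cite[(5.3)]{Bl}.

\begin{lemma}\label{norm}
There is a finite set $B$ of positive diagonal matrices $b$ with $b_n = 1$, depending only on $I$ and $n$, such that
$$\sum_{b\in B}|w_\pi(b)|^2 \gg q^{-(n-1)-\varepsilon}$$
for all $q \in \NN$ and all $\pi \in \cF_I(q)$.
\end{lemma}

\textbf{Proof.} Let $s > 1$. Dropping the condition $\nu_n = 0$ and using Cauchy's identity, we find
$$R_p(s) \leq \prod_{i,j}\big(1-\alpha_i(p)\overline{\alpha_j(p)}p^{-s}\big)^{-1}.$$
For $p \nmid q$ the right hand side is $L_p(s,\pi\times\tilde\pi)$. For $p \mid q$ it is $O(1)$ by \eqref{lrs}, whereas $L_p(s,\pi\times\tilde\pi) \geq 1$ because its coefficients are non-negative. By \eqref{li}, the residue in \eqref{rs} is therefore $O(q^\varepsilon)$. The gamma factors are bounded on $\Omega$, and the index is $O(q^{n-1+\varepsilon})$. Since $\varepsilon$ is arbitrary, we get $|\rho_\pi|^2 \gg q^{-(n-1)-\varepsilon}$.

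As $b$ varies, the open sets $\{\mu \mid W_\mu(b) \neq 0\}$ cover $\Omega$. Let $B$ index a finite subcover. Then $\sum_{b\in B}|W_\mu(b)|^2$ is continuous and positive on $\Omega$, and hence bounded away from zero. \hfill $\square$\\

The archimedean counterpart of $\lambda_\pi(m)$, with $1/t$ in the role of $m$, is
$$\Lambda_\mu(t) = \int_{A_n(t)} a^\mu e^{-\pi\|a\|^2}\, \dd^\times a, \qquad t > 0.$$
On $A_n(t)$ we have $1/a_j \leq \|a\|^{n-1}/t$, so this integral and those in the next proof converge absolutely. The following counterpart of \eqref{hecke} is a form of the eigenvalue equation for the Baxter operator \cite{GLO}.

\begin{lemma}\label{baxter}
For $t > 0$ and every positive diagonal matrix $b$ we have
$$\Lambda_\mu(t)\,w_\pi(b) = \int_{A_n(t)} w_\pi(ba)\,Q_b(a)\, \dd^\times a, \qquad Q_b(a) = \exp\Big(-\pi\|a\|^2 - \pi\sum_{j=2}^n\frac{b_{j-1}^2}{b_j^2a_j^2}\Big).$$
\end{lemma}

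\textbf{Proof.} Let $\Phi(g) = t^{(n-1)/2}e^{-\pi\|g\|^2}$ for $g \in X_n(t)$. The entries of $ua$ above the diagonal are $u_{ij}a_j$, and $t^{(n-1)/2}\prod_ja_j^{1-j} = \delta(a)^{1/2}$ for $a \in A_n(t)$. Hence for real $\eta_2,\ldots,\eta_n$ we have
\begin{equation}\label{fourier}
\int_{U_n(\RR)}\Phi(ua)\,e\Big(\sum_{j=2}^n\eta_ju_{j-1,j}\Big)\dd u = \delta(a)^{1/2}\exp\Big(-\pi\|a\|^2 - \pi\sum_{j=2}^n\frac{\eta_j^2}{a_j^2}\Big).
\end{equation}
By Selberg's mean value property \cite{Se} we have
$$\int_{K_n}\varphi_\pi(z\kappa g)\, \dd\kappa = \varphi_\pi(z)\int_{K_n}\chi_\mu(\kappa g)\, \dd\kappa$$
for all $z$ and $g$. We integrate this against the bi-$K_n$-invariant function $\Phi$ and use \eqref{fourier} with $\eta = 0$ to get
$$\int_{X_n(t)}\varphi_\pi(zg)\Phi(g)\, \dd g = \varphi_\pi(z)\int_{X_n(t)}\chi_\mu(g)\Phi(g)\, \dd g = \Lambda_\mu(t)\varphi_\pi(z).$$
Taking Fourier coefficients in $z$, we see that the function $W(z) = \int_{U_n(\ZZ)\backslash U_n(\RR)}\varphi_\pi(uz)\overline{\psi_1(u)}\, \dd u$ satisfies
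$$\Lambda_\mu(t)W(b) = \int_{X_n(t)}W(bg)\Phi(g)\, \dd g = \int_{A_n(t)}W(ba)\int_{U_n(\RR)}\Phi(ua)\psi_1(bub^{-1})\, \dd u\, \frac{\dd^\times a}{\delta(a)}.$$
Now insert \eqref{fourier} with $\eta_j = b_{j-1}/b_j$ and divide by $\delta(b)^{1/2}$. \hfill $\square$\\

It remains to see that $\lambda_\pi$ and $\Lambda_\mu$ detect non-temperedness. At both kinds of places we remove the poles belonging to all but one of the local parameters. Part (a) and its proof are as in \cite[Lemma 4]{Bl}.

\begin{lemma}\label{growth}
{\rm (a)} For a prime $p \nmid q$ and an integer $l \geq n-1$ we have
$$\sum_{j=0}^{n-1}|\lambda_\pi(p^{l-j})|^2 \gg_p p^{2l\sigma_\pi(p)}.$$

{\rm (b)} Let $r = e^{1/T}$. There is $t_0 = t_0(I,n) > 0$ such that for $0 < t \leq t_0$ we have
$$\sum_{j=0}^{n-1}|\Lambda_\mu(r^jt)|^2 \gg t^{-2\sigma_\pi(\infty)}.$$
\end{lemma}

\textbf{Proof.} (a) Order the parameters so that $|\alpha_1(p)| = p^{\sigma_\pi(p)}$. In the identity
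$$\prod_{j=2}^n(1-\alpha_j(p)x)\sum_{l\geq0}\lambda_\pi(p^l)x^l = \sum_{l\geq0}\alpha_1(p)^lx^l$$
the polynomial on the left has degree $n-1$ and coefficients $O_p(1)$ by \eqref{lrs}. The claim follows from the coefficient of $x^l$.

(b) Directly from the definition we have
$$\int_0^\infty\Lambda_\mu(t)t^s\frac{\dd t}{t} = 2^{-n}\prod_{j=1}^n\Gamma_\RR(s+\mu_j), \qquad \Re s > \frac12.$$
This is symmetric in $\mu$, so we may assume that $\Re\mu_1 = -\sigma_\pi(\infty)$. The function
$$E(z) = (1-r^{-z})\Gamma_\RR(z)$$
is holomorphic in $\Re z > -2$, and its only zeros there are the non-zero integral multiples of $2\pi iT$. Hence $|E(\mu_j-\mu_1)| \gg 1$ uniformly on $\Omega$. Write $\prod_{j=2}^n(1-r^{-\mu_j}x) = \sum_{j=0}^{n-1}c_jx^j$, so that $c_j \ll 1$. Mellin inversion gives
$$2^n\sum_{j=0}^{n-1}c_j\Lambda_\mu(r^jt) = \int_{\Re s = 1}\Gamma_\RR(s+\mu_1)\prod_{j=2}^nE(s+\mu_j)\,t^{-s}\frac{\dd s}{2\pi i}.$$
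We move the contour to $\Re s = -1$ and pass only the simple pole at $s = -\mu_1$. On the new line we have $-3/2 \leq \Re(s+\mu_j) \leq -1/2$, so by Stirling's formula the right hand side equals
$$2t^{\mu_1}\prod_{j=2}^nE(\mu_j-\mu_1) + O(t),$$
uniformly on $\Omega$. For sufficiently small $t$ this has absolute value $\gg t^{-\sigma_\pi(\infty)}$. \hfill $\square$

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

We first give the \textbf{proof of Theorem \ref{thm2}}. Fix $t > 0$ and $b \in B$. For $a \in A_n(t)$ write $a' = {\bf m}^{-1}ba$. The map $a \mapsto a'$ is a measure preserving bijection onto $A_n(D)$ with $D = t\det(b)/m$, and $a'_n = a_n$. On bounded continuous functions on $\Gamma_0(q)\backslash\cH$ consider the linear form
$$\ell(\varphi) = \int_{A_n(t)}\cW_m\varphi(a')\,Q_b(a)\, \dd^\times a.$$
By \eqref{hecke} and Lemma \ref{baxter} we have
\begin{equation}\label{value}
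\ell(\varphi_\pi) = \lambda_\pi(m)\Lambda_\mu(t)w_\pi(b).
\end{equation}
On the other hand, the Cauchy--Schwarz inequality and Theorem \ref{thm3} show that
$$|\ell(\varphi)|^2 \leq \|\varphi\|^2\int_{A_n(t)}M_n(a')\,e^{\pi a_n^2}Q_b(a)^2\, \dd^\times a.$$
Since $1/(a_1a_2) = a_3\cdots a_n/t$, the definition \eqref{defM} gives
$$M_n(a') \ll \Big(1+\frac{m}{q^2t}\Big)\prod_{j=2}^n\Big(a_j+\frac{1}{a_j}\Big).$$
Moreover $e^{\pi a_n^2}Q_b(a)^2 \leq \prod_{j=2}^n\exp(-\pi a_j^2 - \beta/a_j^2)$ for some $\beta > 0$ depending only on $B$. We are left with a product of $n-1$ convergent integrals that do not involve $q$, $m$ or $t$, and so
$$|\ell(\varphi)|^2 \ll \Big(1+\frac{m}{q^2t}\Big)\|\varphi\|^2.$$
We apply this to the finite sum $\varphi = \sum_{\pi\in\cF_I(q)}\overline{\ell(\varphi_\pi)}\,\varphi_\pi$. By orthonormality, both $\ell(\varphi)$ and $\|\varphi\|^2$ equal $\sum_\pi|\ell(\varphi_\pi)|^2$, which is therefore $O(1 + m/(q^2t))$. We insert \eqref{value}, sum over $b \in B$ and use Lemma \ref{norm} to obtain
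$$\sum_{\pi\in\cF_I(q)}|\lambda_\pi(m)|^2|\Lambda_\mu(t)|^2 \ll q^{n-1+\varepsilon}\Big(1+\frac{m}{q^2t}\Big).$$
Finally we add these bounds for $t = r^jt_0/Z$, $0 \leq j \leq n-1$, and the theorem follows from Lemma \ref{growth}(b). \hfill $\square$\\

We conclude with the \textbf{proof of Theorem \ref{thm1}}. If $v = \infty$, then Theorem \ref{thm2} with $m = 1$ and $Z = q^2$ gives
$$q^{4\sigma}N_\infty(\sigma,\cF_I(q)) \leq \sum_{\pi\in\cF_I(q)}q^{4\sigma_\pi(\infty)} \ll q^{n-1+\varepsilon}.$$
If $v = p \nmid q$, let $l \geq n-1$ be the least integer with $p^l \geq q^2$, so that $p^l \ll_p q^2$. Then Lemma \ref{growth}(a) and Theorem \ref{thm2} with $Z = 1$ give
$$q^{4\sigma}N_p(\sigma,\cF_I(q)) \leq \sum_{\pi\in\cF_I(q)}p^{2l\sigma_\pi(p)} \ll_p \sum_{j=0}^{n-1}\sum_{\pi\in\cF_I(q)}|\lambda_\pi(p^{l-j})|^2 \ll_p q^{n-1+\varepsilon},$$
as required. \hfill $\square$

\begin{thebibliography}{JPSS}

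\bibitem[AB]{AB} E. Assing, V. Blomer, \emph{The density conjecture for principal congruence subgroups}, Duke Math. J. \textbf{173} (2024), 1359--1426.

\bibitem[ABN]{ABN} E. Assing, V. Blomer, P. D. Nelson, \emph{Local analysis of the Kuznetsov formula and the density conjecture}, arXiv:2404.05561.

\bibitem[Bl]{Bl} V. Blomer, \emph{Density theorems for ${\rm GL}(n)$}, Invent. Math. \textbf{232} (2023), 783--811; arXiv:1906.07459.

\bibitem[BBM]{BBM} V. Blomer, J. Buttcane, P. Maga, \emph{Applications of the Kuznetsov formula on ${\rm GL}(3)$ II: the level aspect}, Math. Ann. \textbf{369} (2017), 723--759.

\bibitem[DR]{DR} R. Dabrowski, M. Reeder, \emph{Kloosterman sets in reductive groups}, J. Number Theory \textbf{73} (1998), 228--255.

\bibitem[GLO]{GLO} A. Gerasimov, D. Lebedev, S. Oblezin, \emph{Baxter operator and Archimedean Hecke algebra}, Comm. Math. Phys. \textbf{284} (2008), 867--896.

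\bibitem[GJ]{GJ} R. Godement, H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. \textbf{260}, Springer, 1972.

\bibitem[Hu]{Hu} P. Humphries, \emph{Density theorems for exceptional eigenvalues for congruence subgroups}, Algebra Number Theory \textbf{12} (2018), 1581--1610.

\bibitem[Iw1]{Iw1} H. Iwaniec, \emph{Small eigenvalues of Laplacian for $\Gamma_0(N)$}, Acta Arith. \textbf{56} (1990), 65--82.

\bibitem[Iw2]{Iw2} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Grad. Stud. Math. \textbf{53}, Amer. Math. Soc., 2002.

\bibitem[Ja]{Ja} H. Jacquet, \emph{Fonctions de Whittaker associ\'ees aux groupes de Chevalley}, Bull. Soc. Math. France \textbf{95} (1967), 243--309.

\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. \textbf{256} (1981), 199--214.

\bibitem[JS]{JS} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. \textbf{103} (1981), 499--558.

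\bibitem[Li]{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010), 727--755.

\bibitem[LP]{LP} J. D. Lichtman, A. Pascadi, \emph{Density theorems for ${\rm GL}_n$ via Rankin--Selberg $L$-functions}, arXiv:2408.13682.

\bibitem[LRS]{LRS} W. Luo, Z. Rudnick, P. Sarnak, \emph{On the generalized Ramanujan conjecture for ${\rm GL}(n)$}, Proc. Sympos. Pure Math. \textbf{66}, Part 2 (1999), 301--310.

\bibitem[Mi]{Mi} M. Miyauchi, \emph{Whittaker functions associated to newforms for ${\rm GL}(n)$ over $p$-adic fields}, J. Math. Soc. Japan \textbf{66} (2014), 17--24.

\bibitem[MS]{MS} W. M\"uller, B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for ${\rm GL}_n$}, Geom. Funct. Anal. \textbf{14} (2004), 58--93.

\bibitem[Sa]{Sa} P. Sarnak, \emph{Diophantine problems and linear groups}, Proceedings of the ICM (Kyoto, 1990), Vol. I, 459--471.

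\bibitem[Se]{Se} A. Selberg, \emph{Harmonic analysis and discontinuous groups in weakly symmetric Riemannian spaces with applications to Dirichlet series}, J. Indian Math. Soc. \textbf{20} (1956), 47--87.

\bibitem[Sh]{Sh} T. Shintani, \emph{On an explicit formula for class-$1$ ``Whittaker functions'' on ${\rm GL}_n$ over $\mathfrak{P}$-adic fields}, Proc. Japan Acad. \textbf{52} (1976), 180--182.

\bibitem[St]{St} E. Stade, \emph{Archimedean $L$-factors on ${\rm GL}(n)\times{\rm GL}(n)$ and generalized Barnes integrals}, Israel J. Math. \textbf{127} (2002), 201--219.

\bibitem[Ve]{Ve} A. Venkatesh, \emph{Large sieve inequalities for ${\rm GL}(n)$-forms in the conductor aspect}, Adv. Math. \textbf{200} (2006), 336--356.

\end{thebibliography}

\end{document}
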